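\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\jump}[1]{[\![#1]\!]}
\allowdisplaybreaks

\title{Lagrangian flow of the two-dimensional Navier--Stokes equations forced by space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study fluid particles in the stationary solution of the two-dimensional Navier--Stokes equations with viscosity $\nu$, forced by space-time white noise of intensity $\sigma$. The velocity is not a function, so the equation of the particles has no classical meaning. We prove that, almost surely, exactly one trajectory passes through every point of space-time, and that the trajectories form a flow of area-preserving H\"older homeomorphisms. Nearby particles separate at a doubly exponential rate: the logarithm of their distance decays like $e^{-\lambda t}$, where $\lambda=\sigma^2/(16\pi\nu^2)$. Consequently, a passive scalar of diffusivity $\kappa$ begins to lose energy at time $\lambda^{-1}\log\log(1/\kappa)+O(1)$. No smallness is assumed.
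\end{abstract}

\tableofcontents

\section{Introduction}

A fluid can be described by its velocity field or by the paths of its particles. For smooth fields the two descriptions are equivalent. For solutions of singular stochastic partial differential equations, it is not clear that the second description exists. We consider this question for the Navier--Stokes equations (NSE) on $\T^2=\R^2/(2\pi\Z)^2$,
\begin{equation}\label{nse}
\partial_t u+(u\cdot\nabla)u+\nabla p=\nu\Delta u+\sigma\xi,\qquad \nabla\cdot u=0,
\end{equation}
where $\nu,\sigma>0$, the field $u$ has mean zero, and $\xi$ is a space-time white noise (STWN) with its spatial mean removed.

The Eulerian theory of \eqref{nse} is well developed. Albeverio and Cruzeiro \cite{AC90} constructed solutions from the Gaussian enstrophy measure $\mu$. Da Prato and Debussche \cite{DD02} proved global well-posedness for $\mu$-almost every initial datum, and Albeverio and Ferrario \cite{AF04} proved pathwise uniqueness among solutions that leave $\mu$ invariant. Zhu and Zhu \cite{ZZ17} established the strong Feller property. Hairer and Rosati \cite{HR24} and Hairer and Zhao \cite{HZ24} obtained global bounds without using $\mu$. In all these works $u(t)$ has the roughness of a logarithmically correlated field. It is a distribution, and the right side of
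\begin{equation}\label{ode}
\dot\gamma_t=u(t,\gamma_t)
\end{equation}
is undefined.

The Lagrangian theory of the NSE has required much more regularity. Chemin and Lerner \cite{CL95} constructed the flow of finite-energy solutions in two dimensions. The theory of DiPerna and Lions \cite{DL89}, in the quantitative form of Crippa and De Lellis \cite{CD08}, asks for an integrable velocity gradient. Bedrossian, Blumenthal and Punshon-Smith \cite{BBP22} proved that the particles of the randomly forced NSE have a positive Lyapunov exponent, and in \cite{BBP21} that scalars of diffusivity $\kappa$ are dissipated on the time scale $\log(1/\kappa)$. The Fourier coefficients of their forcing decay faster than $|k|^{-5}$, and their flow consists of diffeomorphisms. Cooperman and Rowan \cite{CR26} treated degenerate smooth forcing.

Oscillation in time can compensate for roughness in space. The primitive
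\[
A_{s,t}(x)\triangleq\int_s^t u(\tau,x)\,d\tau
\]
is a continuous function (Lemma \ref{lem:reg}), which suggests the nonlinear Young theory of Catellier and Gubinelli \cite{CG16}. Its uniqueness criterion asks for H\"older regularity of order $a>\frac12$ in time with values in a space of functions having more than one derivative. Parabolic scaling offers only $2-2a<1$ derivatives. The borderline is familiar for velocity fields that are white in time, where a covariance with modulus $|r|^2\log(1/|r|)$ still generates a flow of homeomorphisms; see \cite{M99,AR02,FZ05}, and \cite{LR02} for rougher fields. Those results rest on independence in time. For recent work on prescribed random fields with time correlations we refer to \cite{CHR26}, on multiscale H\"older fields, and to \cite{OU26}, on Ornstein--Uhlenbeck fields. To the best of our knowledge, the well-posedness of \eqref{ode} for the solution of the nonlinear equation \eqref{nse} has remained open. We settle it for the stationary solution, and we determine how fast its particles separate.

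Let us fix notation. We write $|x-y|$ for the distance on $\T^2$, $\Delta_j$ for the Littlewood--Paley blocks, and $\cC^a=B^a_{\infty,\infty}$. Implicit constants may depend on $\nu$ and $\sigma$. Split $\Z^2\setminus\{0\}$ into a half-lattice and its negative, and set
\[
e_k(x)\triangleq\frac{\sqrt2}{2\pi}\frac{k^\perp}{|k|}\cos(k\cdot x)\qquad\text{or}\qquad e_k(x)\triangleq\frac{\sqrt2}{2\pi}\frac{k^\perp}{|k|}\sin(k\cdot x)
\]
on the first and second half, respectively. These fields form an orthonormal basis of the mean-zero, divergence-free fields, and we write $u=\sum_ku_ke_k$. Under $\mu$ the $u_k$ are independent centered Gaussians of variance $\sigma^2/(2\nu|k|^2)$. \emph{Throughout, $u$ is the stationary solution of \cite{DD02}, with $u(t)\sim\mu$.} The properties of $u$ that we use are listed in Lemma \ref{lem:facts}.

A \emph{cut-off} is a smooth, radial, compactly supported function $f:\R^2\to[0,1]$ that equals one on the unit ball. We denote by $u^\epsilon$ the image of $u$ under the Fourier multiplier $f(\epsilon k)$. For a continuous path $w:\R_+\to\R^2$ with $w_0=0$, let
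\begin{equation}\label{flow}
\phi^{\epsilon,w}_{s,t}(x)=x+\int_s^tu^\epsilon(\tau,\phi^{\epsilon,w}_{s,\tau}(x))\,d\tau+w_t-w_s,\qquad s,t\ge0.
\end{equation}
These maps are area-preserving diffeomorphisms. We omit $w$ when $w=0$. In the spirit of Davie \cite{D08}, we call a continuous path $\gamma$ a \emph{trajectory} of $u$ if on each compact time interval there are $\zeta>1$ and $K<\infty$ such that
\begin{equation}\label{davie}
|\gamma_t-\gamma_s-A_{s,t}(\gamma_s)|\le K(t-s)^\zeta\qquad\text{for all }s\le t.
\end{equation}
For a smooth velocity this is equivalent to \eqref{ode}.

\begin{theorem}\label{thm}
Let $\nu,\sigma>0$ and $\lambda\triangleq\sigma^2/(16\pi\nu^2)$. There are constants $C$ and $R_*$, depending only on $\nu$ and $\sigma$, such that the following holds.
\begin{enumerate}
\item \emph{(Flow.)} As $\epsilon\to0$, $\phi^\epsilon$ converges in probability, locally uniformly in $(s,t,x)$, to a limit $\phi$ that does not depend on the cut-off. Almost surely, for all $s,\tau,t\ge0$, we have $\phi_{\tau,t}\circ\phi_{s,\tau}=\phi_{s,t}$, and $\phi_{s,t}$ is an area-preserving homeomorphism that is H\"older continuous with exponent $\exp(-C|t-s|^{1/2}-C|t-s|)$.
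\item \emph{(Uniqueness.)} Almost surely, for every $s\ge0$ and every $x\in\T^2$, the path $t\mapsto\phi_{s,t}(x)$ is the only trajectory of $u$ that passes through $x$ at time $s$.
\item \emph{(Separation.)} Let $x\ne y$ and $\rho_t\triangleq-\log|\phi_{0,t}(x)-\phi_{0,t}(y)|$. For every $R\ge R_*$, with probability at least $1-C/R$,
\[
\Big|\frac{\rho_t}{\rho_0e^{-\lambda t}}-1\Big|\le CR^{-1/8}\qquad\text{for all $t\ge 0$ such that }\rho_0e^{-\lambda t}\ge R.
\]
\item \emph{(Dissipation.)} Let $\theta_0\in L^2(\T^2)$ be deterministic and non-constant, and let $\kappa>0$. For each $t$, the solution of $\partial_t\theta+u^\epsilon\cdot\nabla\theta=\kappa\Delta\theta$, $\theta(0)=\theta_0$, converges in $L^2(\Omega\times\T^2)$ as $\epsilon\to0$ to a limit $\theta^\kappa(t)$. Set
\[
\cE_\kappa(t)\triangleq\|\theta_0\|_{L^2}^2-\E\|\theta^\kappa(t)\|_{L^2}^2,\qquad t_\kappa\triangleq\lambda^{-1}\log\log(1/\kappa).
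\]
Then, for any times $t(\kappa)\ge0$, as $\kappa\to0$,
\[
\cE_\kappa(t(\kappa))\to0\quad\Longleftrightarrow\quad t(\kappa)-t_\kappa\to-\infty.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (3) says that a small distance $r$ becomes $r^{e^{-\lambda t}+o(1)}$ at time $t$. Thus the Lyapunov exponent is infinite, and $\lambda$ takes its place. By Fubini's theorem, for each $t>0$ the map $\phi_{0,t}$ almost surely fails to belong to $B^a_{1,\infty}$ when $a>e^{-\lambda t}$. In particular it has unbounded variation, and the H\"older exponent in part (1) must decay exponentially in time. Part (4) excludes anomalous dissipation on bounded time intervals, but shows that dissipation starts much earlier than at time $\log(1/\kappa)$.
\end{remark}

\begin{remark}
Parts (1) and (2) remain true for any initial law that is absolutely continuous with respect to $\mu$. For an arbitrary mean-zero, divergence-free datum in the closure of the smooth fields in $\cC^a$, $-\frac12<a<0$, they hold at all positive times. Indeed, the equation is globally well-posed and strong Feller there \cite{ZZ17}, and $\mu$ is invariant with full support, so the law of the solution at any positive time is absolutely continuous with respect to $\mu$. We make no claim about particles released at time zero from such data, or about noise for which $\mu$ is not invariant. Part (4) locates the onset of dissipation; it does not assert that all the energy is lost near $t_\kappa$.
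\end{remark}

\begin{remark}
Let us describe the proof and the origin of its tools. Since $u$ is incompressible, the velocity together with two uniformly distributed particles is a stationary process. Both the nonlinearity and the transport of the particles belong to the antisymmetric part of its generator. They therefore cancel when the forward and backward It\^o formulas are added. This is the decomposition of Lyons and Zheng \cite{LZ88}, in the form of the It\^o trick of Gubinelli and Jara \cite{GJ13}. We apply it to the logarithmic distance of Crippa and De Lellis \cite{CD08}. At distance $\delta$ it gives Gaussian tails with variance of order $T\log(1/\delta)$, which for small $T$ is just enough to pay for localizing the particles in discs of radius $\delta$. The step from a H\"older flow to uniqueness of all trajectories follows Shaposhnikov \cite{S16}. For part (3) we add a corrector, as in the perturbed test function method \cite{PSV77}, and split the resulting quadratic terms into Wiener chaoses. The zeroth chaos diverges logarithmically and produces $\lambda$. Part (4) uses the fluctuation-dissipation identity of Drivas and Eyink \cite{DE17}.
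\end{remark}

\section{Proof of Theorem \ref{thm}: Construction of the flow}\label{sec:flow}

\subsection{A martingale estimate}

For a function $\chi$ of finitely many modes, let $D\chi=(\partial\chi/\partial u_k)_k$ and
\[
S\chi\triangleq\sum_k\Big(\frac{\sigma^2}{2}\frac{\partial^2\chi}{\partial u_k^2}-\nu|k|^2u_k\frac{\partial\chi}{\partial u_k}\Big).
\]
Fix two sets of deterministic data $(f,\epsilon,w)$ and $(f',\epsilon',w')$, and denote their flows \eqref{flow} by $\psi$ and $\psi'$. Let $x_0,y_0$ be independent, uniformly distributed on $\T^2$, and independent of $u$. Put $x_t=\psi_{0,t}(x_0)$ and $y_t=\psi'_{0,t}(y_0)$.

\begin{lemma}\label{lem:ito}
Let $\chi(u,x,y,z)$ be a polynomial in finitely many $u_k$ whose coefficients are smooth in $(x,y,z)\in\T^2\times\T^2\times\R^2$. Set $Z_t=(u(t),x_t,y_t,w_t-w'_t)$. Then for all $a,b,T>0$,
\[
\PP\Big(\sup_{s,t\in[0,T]}\Big|\int_s^tS\chi(Z_\tau)\,d\tau\Big|>a,\quad\sigma^2\int_0^T|D\chi(Z_\tau)|^2d\tau\le b\Big)\le4e^{-a^2/(8b)}.
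\]
\end{lemma}

\begin{proof}
Suppose first that $w,w'$ are smooth, and replace $u$ by the stationary Galerkin solution $u^{(n)}$ of Lemma \ref{lem:facts}, with $n$ large. The process $(u^{(n)}(t),x_t,y_t)$ is a finite-dimensional diffusion with generator $S+\mathcal V_t$, where
\[
\mathcal V_t=\Pi_nB(u)\cdot D+(u^\epsilon(x)+\dot w_t)\cdot\nabla_x+(u^{\epsilon'}(y)+\dot w'_t)\cdot\nabla_y.
\]
The vector field $\mathcal V_t$ is complete and preserves $\mu_n\otimes dx\,dy$, while $S$ is symmetric for this measure. Hence the law of the process is constant in time, and its time reversal on $[0,T]$ has generator $S-\mathcal V_{T-t}$. (One may see this by alternating the self-adjoint semigroup of $S$ with the unitary flow of $\mathcal V_t$ and taking adjoints.) Write $\partial_\tau$ for the time derivative of $\chi$ through $w-w'$. It\^o's formula in the two directions gives
\begin{align*}
\chi(Z_t)-\chi(Z_s)&=\int_s^t(S+\mathcal V_\tau+\partial_\tau)\chi\,d\tau+M_t-M_s,\\
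\chi(Z_s)-\chi(Z_t)&=\int_s^t(S-\mathcal V_\tau-\partial_\tau)\chi\,d\tau+\hat M_{T-s}-\hat M_{T-t}.
\end{align*}
Here $M$ and $\hat M$ are continuous martingales, in the forward and backward filtrations respectively, with the same total quadratic variation $\sigma^2\int_0^T|D\chi|^2d\tau$. Adding the two identities, we obtain $|\int_s^tS\chi\,d\tau|\le\sup|M|+\sup|\hat M|$. The claim follows from \eqref{expmart}.

The two quantities in the statement are continuous functions of $x_0,y_0,w,w'$ and of the paths of finitely many modes. If we replace ``$\le b$'' by ``$<b'$'' with $b'>b$, the event is open. We may therefore let $n\to\infty$, approximate continuous paths by smooth ones, and finally let $b'\downarrow b$.
\end{proof}

\begin{lemma}\label{lem:reg}
For all $\eta>0$ and $p,T<\infty$ we have $\E\sup_{t\le T}\|u(t)\|_{\cC^{-\eta}}^p<\infty$. Moreover, almost surely $A_{0,\cdot}\in C^{3/4}([0,T];\cC^{2/5})$.
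\end{lemma}

\begin{proof}
We may take $T=1$. Fix $x$. Since $\sum_{|k|\sim2^j}|k|^{-2}\lesssim1$, the Gaussian variable $\Delta_ju(t,x)$ has moments bounded uniformly in $j$. By \eqref{modes},
\[
\|\Delta_ju(t,x)-\Delta_ju(s,x)\|_{L^p(\Omega)}\lesssim_p2^{3j}|t-s|^{1/2}.
\]
For small $\eta$, interpolation bounds the same increment by $2^{\eta j/2}|t-s|^{\eta/12}$. The first claim follows from Besov embedding and Kolmogorov's criterion, with $p$ large.

Next apply Lemma \ref{lem:ito} to $\chi=\Delta_j(\nu\Delta)^{-1}u(x)$, which does not depend on the particles. Here $S\chi=\Delta_ju(x)$ and $|D\chi|^2\lesssim2^{-2j}$. Together with the trivial bound, this gives
\[
\|\Delta_jA_{s,t}(x)\|_{L^p(\Omega)}\lesssim_p\min\{|t-s|,\,2^{-j}|t-s|^{1/2}\}\le2^{-9j/20}|t-s|^{31/40}.
\]
Since $\frac9{20}>\frac25$ and $\frac{31}{40}>\frac34$, the second claim follows in the same way.
\end{proof}

\subsection{Logarithmic distance of two particles}

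Let $d(r)^2\triangleq\sum_{i=1}^2(2-2\cos r_i)$. Then $d(x-y)$ is comparable to $|x-y|$, and it is the Euclidean distance of $x$ and $y$ under the standard embedding $\T^2\subset\R^4$. For $\delta\in(0,\frac12]$ define
\[
\ell_\delta(r)\triangleq\tfrac12\log(d(r)^2+\delta^2),\qquad\bar r_t\triangleq x_t-y_t-(w_t-w'_t),\qquad O_\delta\triangleq\sup_{s,t\in[0,T]}|\ell_\delta(\bar r_t)-\ell_\delta(\bar r_s)|.
\]

\begin{lemma}\label{lem:log}
Assume that the two sets of data coincide, or that $\epsilon,\epsilon'\le\delta$ and $\sup_{[0,T]}|w-w'|\le\delta$. There is $C_0=C_0(\nu,\sigma)$ such that for all $p\ge1$,
\[
\E\,e^{pO_\delta}\le5\,\delta^{-C_0p^2T}.
\]
\end{lemma}

\begin{proof}
The path $\bar r$ is $C^1$, and $\frac{d}{dt}\ell_\delta(\bar r_t)=\sum_kg_ku_k$, where
\[
g_k=\nabla\ell_\delta(\bar r_t)\cdot\big(f(\epsilon k)e_k(x_t)-f'(\epsilon'k)e_k(y_t)\big).
\]
This derivative equals $S\chi$ for $\chi=-\sum_kg_ku_k/(\nu|k|^2)$. Put $h=(d(\bar r_t)^2+\delta^2)^{1/2}$, so that $|\nabla\ell_\delta(\bar r_t)|\le1/h$. Every cut-off satisfies $|1-f(\epsilon k)|\le\min\{1,\epsilon|k|\}$. Under either hypothesis we therefore have $|g_k|\lesssim h^{-1}\min\{1,|k|h\}$, and so
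\[
|D\chi|^2\lesssim\sum_k\frac{\min\{1,|k|^2h^2\}}{h^2|k|^4}\lesssim\log(e+1/h)\lesssim\log(1/\delta).
\]
Lemma \ref{lem:ito} now gives $\PP(O_\delta>a)\le4e^{-a^2/(8b)}$ with $b=CT\log(1/\delta)$. Hence $\E\exp(O_\delta^2/(16b))\le5$, and we conclude using $pO_\delta\le O_\delta^2/(16b)+4p^2b$.
\end{proof}

\begin{proposition}\label{prop:holder}
For $\alpha\in(0,1)$ let $T_\alpha\triangleq(1-\alpha)^2/(128C_0)$. Uniformly in the data,
\begin{equation}\label{holder}
\E H(\psi)\lesssim_\alpha1,\qquad\text{where}\quad H(\psi)\triangleq\sup_{s,t\in[0,T_\alpha]}\ \sup_{x\ne y}\frac{|\psi_{s,t}(x)-\psi_{s,t}(y)|}{|x-y|^\alpha}.
\end{equation}
If $\epsilon,\epsilon'\le\delta\le\frac12$ and $\sup_{[0,T_\alpha]}|w-w'|\le\delta$, then
\begin{equation}\label{compare}
\E\sup_{t\le T_\alpha}\sup_x|\psi_{0,t}(x)-\psi'_{0,t}(x)|\lesssim_\alpha\delta^\alpha.
\end{equation}
\end{proposition}

\begin{proof}
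Take $T=T_\alpha$, $p=16/(1-\alpha)$ and $\alpha'=1-(1-\alpha)/4$. Then $C_0pT=(1-\alpha)/8$ and $4/p=(1-\alpha)/4$.

Let both particles move with $\psi$, and write $r_t=x_t-y_t$. Given $s$, choose a dyadic $\delta\le\frac12$ comparable to $d(r_s)$. Then $d(r_t)\lesssim\delta e^{O_\delta}$ for every $t\le T$. Hence
\[
\sup_{s,t\in[0,T]}\frac{d(r_t)^p}{d(r_s)^{\alpha'p}}\lesssim_\alpha\sum_{\delta\text{ dyadic}}\delta^{(1-\alpha')p}e^{pO_\delta}.
\]
By Lemma \ref{lem:log}, the right side has expectation at most $5\sum_\delta\delta^2$. The substitution $(x,y)=(\psi_{0,s}(x_0),\psi_{0,s}(y_0))$ preserves Lebesgue measure, so
\[
\E\sup_{s,t\in[0,T]}\iint\frac{d(\psi_{s,t}(x)-\psi_{s,t}(y))^p}{d(x-y)^{\alpha'p}}\,dx\,dy\lesssim_\alpha1.
\]
Since $\alpha'-4/p\ge\alpha$, Morrey's inequality \eqref{morrey} gives \eqref{holder}.

Now let the particles move with $\psi$ and $\psi'$ respectively. If $x_0$ and $y_0$ lie within $\delta$ of a point $x$, then for $t\le T$,
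\[
|\psi_{0,t}(x)-\psi'_{0,t}(x)|\lesssim(H(\psi)+H(\psi'))\delta^\alpha+\delta e^{O_\delta}.
\]
Average over such $x_0,y_0$. By H\"older's inequality, the average of the last term is at most
\[
C\delta\Big(\delta^{-4}\iint_{\T^2\times\T^2}e^{pO_\delta}\,dx_0\,dy_0\Big)^{1/p}.
\]
This bound does not depend on $x$, and its expectation is $\lesssim\delta^{1-4/p-C_0pT}\le\delta^\alpha$. This proves \eqref{compare}.
\end{proof}

\subsection{Convergence: proof of part (1)}\label{sec:conv}

Fix $w$. By \eqref{compare}, the maps $\phi^{\epsilon,w}_{0,t}$ are Cauchy in probability, uniformly in $t\le T_\alpha$ and $x$, and different cut-offs give the same limit. The inverse maps satisfy
\[
\sup_x|\psi_{t,0}(x)-\psi'_{t,0}(x)|\le H(\psi')\sup_x|\psi_{0,t}(x)-\psi'_{0,t}(x)|^\alpha,
\]
so they converge too, and hence so does $\phi^{\epsilon,w}_{s,t}=\phi^{\epsilon,w}_{0,t}\circ\phi^{\epsilon,w}_{s,0}$. By stationarity the same holds on each interval $[iT_\alpha,(i+1)T_\alpha]$. Composing these maps, we obtain a limit $\phi^w$ for all times.

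The flow property and the preservation of area pass to uniform limits. By Fatou's lemma, \eqref{holder} and \eqref{compare} remain valid when one or both flows are replaced by their limits. As all the bounds are uniform in $w$, the construction also applies to a random path $w$ independent of $u$.

Almost surely, the $\alpha$-H\"older constant of $\phi$ is finite on every interval $[iT_\alpha,(i+1)T_\alpha]$, simultaneously for all $\alpha=1-2^{-j}$. Let $h=|t-s|>0$. If $h\le T_{1/2}$, take the largest $j$ with $T_{1-2^{-j}}\ge h$. Then $2^{-j}\lesssim h^{1/2}$, and $\phi_{s,t}$ is a composition of at most two maps of exponent $1-2^{-j}$. If $h>T_{1/2}$, it is a composition of $O(h)$ maps of exponent $\frac12$. In both cases we obtain the exponent in part (1).

\subsection{Uniqueness of trajectories: proof of part (2)}

We work on a bounded time interval, and let $\|A\|$ be the norm in Lemma \ref{lem:reg}. The primitives $A^\epsilon$ of $u^\epsilon$ converge uniformly to $A$, and $\|A^\epsilon\|\lesssim\|A\|$. Let $\gamma$ be an integral curve of $u^\epsilon$, lifted to $\R^2$, and let $[\gamma]$ be its $C^{3/4}$ seminorm on a subinterval of length at most one. For $s\le\tau\le t$ in this subinterval,
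\[
|A^\epsilon_{\tau,t}(\gamma_s)-A^\epsilon_{\tau,t}(\gamma_\tau)|\lesssim\|A\|[\gamma]^{2/5}(t-s)^{21/20}.
\]
Lemma \ref{lem:sew}, applied to $\Xi_{s,t}=A^\epsilon_{s,t}(\gamma_s)$, gives
\[
|\gamma_t-\gamma_s-A^\epsilon_{s,t}(\gamma_s)|\lesssim\|A\|[\gamma]^{2/5}(t-s)^{21/20}.
\]
In particular $[\gamma]\lesssim\|A\|(1+[\gamma]^{2/5})$, so $[\gamma]$ is bounded independently of $\epsilon$ and of the starting point. We pass to the limit along an almost surely convergent subsequence. It follows that all the paths $t\mapsto\phi_{s,t}(x)$ satisfy \eqref{davie} with $\zeta=21/20$ and a common constant $K$.

Conversely, let $\gamma$ be any trajectory. We may assume that its exponent satisfies $1<\zeta\le21/20$. Subtracting the two bounds \eqref{davie}, we find
\[
|\gamma_{t'}-\phi_{t,t'}(\gamma_t)|\lesssim(t'-t)^\zeta\qquad\text{for }t\le t'.
\]
Choose $\alpha=1-2^{-j}$ with $\alpha\zeta>1$. Fix $t_1$ in an interval $[iT_\alpha,(i+1)T_\alpha]$, and put $F(t)=\phi_{t,t_1}(\gamma_t)$. For $t\le t'$ in that interval,
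\[
|F(t')-F(t)|=|\phi_{t',t_1}(\gamma_{t'})-\phi_{t',t_1}(\phi_{t,t'}(\gamma_t))|\lesssim(t'-t)^{\alpha\zeta}.
\]
Thus $F$ is constant. By the flow property, $\gamma_t=\phi_{s,t}(\gamma_s)$ for all $s$ and $t$. The exceptional null set does not depend on $\gamma$, and part (2) is proved.

\section{Proof of Theorem \ref{thm}: Renormalization of the stretching rate}\label{sec:ren}

For use in part (4), we let the two particles share a Brownian path. Let $w=\sqrt{2\kappa}\,W$, where $\kappa\ge0$ and $W$ is a planar Brownian motion independent of $u$ and of the forcing. Let $(\cF_t)$ be any filtration to which $u$ is adapted, and for which $W$ and the forcing are Brownian motions. We fix
\[
\alpha=\tfrac9{10},\qquad T_0\triangleq\min\{T_\alpha,\ 1,\ \lambda^{-1}\log\tfrac43\},\qquad q\triangleq e^{-\lambda T_0}.
\]
For $\cF_0$-measurable points $x,y$, we write $\rho_t=-\log|\phi^w_{0,t}(x)-\phi^w_{0,t}(y)|$. By stationarity, every statement below also holds with time $0$ replaced by any deterministic time.

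\begin{proposition}\label{prop:step}
If $R$ is sufficiently large and $\kappa\le e^{-R}$, then for all $\cF_0$-measurable $x,y$,
\[
\PP\Big(R\le\rho_0\le8R,\quad\sup_{t\le T_0}|\rho_t-\rho_0e^{-\lambda t}|>CR^{7/8}\Big)\le\frac CR.
\]
\end{proposition}

The proof occupies the rest of this section.

\subsection{Reduction to a smooth flow}

Fix a cut-off $f$ supported in $\{|k|\le2\}$, and set
\[
\epsilon=e^{-12R},\qquad L=R^{3/4},\qquad\eta=\tfrac1{100},\qquad\Omega_R\triangleq\Big\{\sup_{t\le T_0}\|u(t)\|_{\cC^{-\eta}}\le R^\eta\Big\}.
\]
By Lemma \ref{lem:reg}, $\PP(\Omega_R^c)\lesssim1/R$.

Displace $x$ and $y$ by independent vectors that are uniformly distributed in the disc of radius $\epsilon$ and independent of everything else. Call the new points $\tilde x,\tilde y$, and enlarge $\cF_0$ to contain them. Put
\[
x_t=\phi^{\epsilon,w}_{0,t}(\tilde x),\qquad y_t=\phi^{\epsilon,w}_{0,t}(\tilde y),\qquad r_t=x_t-y_t,\qquad\tilde\rho_t=-\log|r_t|.
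\]
By \eqref{holder}, \eqref{compare} and Markov's inequality, outside an event of probability $Ce^{-R}$ the paths $x_t,y_t$ stay within $e^R\epsilon^\alpha=e^{-49R/5}$ of $\phi^w_{0,t}(x),\phi^w_{0,t}(y)$ on $[0,T_0]$. In that case $|\rho_t-\tilde\rho_t|\le1$ whenever $\tilde\rho_t\le9R$.

Let $T_1$ be the minimum of $T_0$ and the exit time of $\tilde\rho$ from $[R/2,9R]$. It suffices to show that, on $\{R\le\rho_0\le8R\}$ and outside an event of probability $C/R$,
\begin{equation}\label{goal}
\sup_{t\le T_1}\Big|\tilde\rho_t-\tilde\rho_0+\lambda\int_0^t\tilde\rho_s\,ds\Big|\lesssim R^{7/8}.
\end{equation}
Indeed, variation of constants then gives $|\tilde\rho_t-\tilde\rho_0e^{-\lambda t}|\lesssim R^{7/8}$ on $[0,T_1]$. Since $q\ge\frac34$, this forces $T_1=T_0$ when $R$ is large.

\subsection{The corrector}

Choose a smooth vector field $g$ on $\T^2$ such that
\[
g(r)=r/|r|^2\quad\text{for }e^{-9R}\le|r|\le e^{-R/2},\qquad|g(r)|\lesssim|r|^{-1},\quad|\nabla g(r)|\lesssim|r|^{-2}\quad\text{for all }r.
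\]
For a field $F$ we write $\jump F\triangleq F(x)-F(y)$, and we always evaluate $g$ at $r=x-y$. Thus
\begin{equation}\label{lip}
|g|\,|\jump F|\lesssim\|\nabla F\|_\infty,\qquad|\nabla g|\,|\jump F|\,|\jump G|\lesssim\|\nabla F\|_\infty\|\nabla G\|_\infty.
\end{equation}
It is essential to keep the contributions of the two particles together in this way, because $|g|$ can be as large as $e^{9R}$.

Let $\cJ$ be the Fourier multiplier with symbol
\[
\frac{f(\epsilon k)-f(k/L)}{(\nu+\kappa)|k|^2}.
\]
It is supported in $L\le|k|\le2/\epsilon$, and $(\nu+\kappa)\Delta\cJ u=-(u^\epsilon-u^{1/L})$. Define $\chi_1\triangleq g\cdot\jump{\cJ u}$, evaluated at $(u(t),x_t,y_t)$. The path $r_t$ is $C^1$, with $\dot r_t=\jump{u^\epsilon}$. It\^o's formula and \eqref{modes} give
\[
d\chi_1=\big(-g\cdot\jump{u^\epsilon-u^{1/L}}+Q(u,u)\big)dt+dM,
\]
where
\begin{align}
Q(a,b)&\triangleq g\cdot\jump{\cJ B(a,b)}+g\cdot\jump{(a^\epsilon\cdot\nabla)\cJ b}+\jump{\cJ b}\cdot(\jump{a^\epsilon}\cdot\nabla)g,\label{Q}\\
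dM&=\sigma\sum_kg\cdot\jump{\cJ e_k}\,d\beta_k+\sqrt{2\kappa}\sum_{i=1}^2g\cdot\jump{\partial_i\cJ u}\,dW_i.\nonumber
\end{align}
Up to time $T_1$ we have $-d\tilde\rho=g\cdot\jump{u^\epsilon}\,dt$. Consequently,
\begin{equation}\label{decomp}
\tilde\rho_0-\tilde\rho_t=\chi_1(0)-\chi_1(t)+M_t+\int_0^tg\cdot\jump{u^{1/L}}\,ds+\int_0^tQ(u,u)\,ds,\qquad t\le T_1.
\end{equation}

\subsection{Terms in the first chaos}

On $\Omega_R$, \eqref{lip} and Lemma \ref{lem:heat} give
\[
|\chi_1|\lesssim L^{-1+\eta}R^\eta\lesssim1,\qquad|g\cdot\jump{u^{1/L}}|\lesssim L^{1+\eta}R^\eta\le R^{7/8}.
\]
On the same event,
\[
\langle M\rangle_{T_0}\lesssim\sum_{|k|\le2/\epsilon}|k|^{-2}+\kappa\sup_{t\le T_0}\|\nabla^2\cJ u\|_\infty^2\lesssim R+e^{-R}\epsilon^{-2\eta}R^{2\eta}\lesssim R.
\]
By \eqref{expmart}, $\PP(\Omega_R,\ \sup_{t\le T_0}|M_t|>R^{7/8})\le2\exp(-cR^{3/4})$. Hence all the terms on the right of \eqref{decomp}, except the last, are $O(R^{7/8})$ outside an event of probability $C/R$.

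\subsection{Terms in the zeroth chaos}

Let $m(r)$ be the mean of $Q(u,u)$ under $\mu$, with $x$ and $y$ fixed. The first term of \eqref{Q} is centered by Lemma \ref{lem:facts}. The second is centered because the mean of $(u^\epsilon\cdot\nabla)\cJ u$ is constant in space. For the third we use the identity, valid for even $c(k)$ of finite support,
\[
\sum_kc(k)\jump{e_k}\otimes\jump{e_k}=\frac1{2\pi^2}\sum_kc(k)(1-\cos(k\cdot r))\frac{k^\perp\otimes k^\perp}{|k|^2}.
\]
Suppose that $e^{-9R}\le|r|\le e^{-R/2}$, and let $\omega_k$ be the angle between $k$ and $r$. Then $\nabla g=|r|^{-2}(I-2r\otimes r/|r|^2)$, so that $k^\perp\cdot(\nabla g)k^\perp=|k|^2|r|^{-2}\cos2\omega_k$. We obtain
\[
m(r)=\frac{\sigma^2}{4\pi^2\nu(\nu+\kappa)}\sum_kf(\epsilon k)\big(f(\epsilon k)-f(k/L)\big)\frac{(1-\cos(k\cdot r))\cos2\omega_k}{|k|^4|r|^2}.
\]
The modes with $|k|>1/|r|$, and those with $L\le|k|<2L$, contribute $O(1)$ to the sum. For $2L\le|k|\le1/|r|$ the factor involving $f$ equals one, and
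\[
1-\cos(k\cdot r)=\tfrac12|k|^2|r|^2\cos^2\omega_k+O(|k|^4|r|^4).
\]
The remainder again contributes $O(1)$. Replacing the main sum by an integral costs $O(1)$, uniformly in the direction of $r$. Since $\int_0^{2\pi}\cos^2\omega\cos2\omega\,d\omega=\pi/2$ and $\kappa R\lesssim1$, we conclude that
\begin{equation}\label{mean}
m(r)=\frac{\sigma^2}{16\pi\nu(\nu+\kappa)}\log\frac1{L|r|}+O(1)=\lambda\log\frac1{|r|}+O(\log R).
\end{equation}

\subsection{Terms in the second chaos}

Let $Q^n$ be defined as in \eqref{Q}, with $B(a,b)$ replaced by $B(a^{1/n},b^{1/n})$. It depends on finitely many modes and has the same mean $m(r)$. Write $P_\tau=e^{\nu\tau\Delta}$. The centered product $u_ku_l-\E_\mu[u_ku_l]$ is an eigenfunction of $S$ with eigenvalue $-\nu(|k|^2+|l|^2)$. Hence
\[
\chi_2\triangleq-\int_0^\infty\big(Q^n(P_\tau u,P_\tau u)-\E_\mu[Q^n(P_\tau u,P_\tau u)]\big)\,d\tau\qquad\text{satisfies}\qquad S\chi_2=Q^n(u,u)-m(r).
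\]

\begin{lemma}\label{lem:grad}
Uniformly in $n$, $x$ and $y$, we have $|D\chi_2|\lesssim RL^{-1+\eta}\|u\|_{\cC^{-\eta}}$.
\end{lemma}

\begin{proof}
By homogeneity we may assume that $\|u\|_{\cC^{-\eta}}=1$. Let $h$ be mean-zero and divergence-free, with $\|h\|_{L^2}\le1$. The derivative of $\chi_2$ in the direction $h$ is
\[
-\int_0^\infty\big(Q^n(P_\tau h,P_\tau u)+Q^n(P_\tau u,P_\tau h)\big)\,d\tau.
\]
By \eqref{lip},
\begin{equation}\label{three}
|Q^n(a,b)|\lesssim\|\nabla\cJ B(a^{1/n},b^{1/n})\|_\infty+\|\nabla a^\epsilon\|_\infty\|\nabla\cJ b\|_\infty+\|a^\epsilon\|_\infty\|\nabla^2\cJ b\|_\infty.
\end{equation}
Below, $\sum_i$ runs over the blocks with $2^i\gtrsim L$. Lemma \ref{lem:heat} gives, for $j=0,1$,
\begin{align*}
\|\nabla^jP_\tau u\|_\infty&\lesssim\tau^{-(j+\eta)/2},&\|\nabla^{j+1}\cJ P_\tau u\|_\infty&\lesssim\sum_i2^{(j-1+\eta)i}e^{-c\tau4^i},\\
\|\nabla^jP_\tau h\|_\infty&\lesssim\tau^{-(j+1)/2},&\|\nabla^{j+1}\cJ P_\tau h\|_\infty&\lesssim\sum_i2^{ji}e^{-c\tau4^i}.
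\end{align*}
These bounds also hold after any cut-off is applied. We use repeatedly that $\int_0^\infty\tau^{-e}\exp(-c\tau4^i)\,d\tau\lesssim2^{(2e-2)i}$ for a fixed exponent $e<1$.

For the first term of \eqref{three}, note that $\nabla\cJ\mathcal P\operatorname{div}$ has order zero. For either order of the arguments, this term is therefore at most
\[
C\sum_i\|\Delta_i(P_\tau u^{1/n}\otimes P_\tau h^{1/n})\|_\infty\lesssim\sum_i\min\{\tau^{-(1+\eta)/2},\,2^{-i}\tau^{-1-\eta/2}\}.
\]
The two bounds come from the supremum norms of the product and of its gradient. Splitting the integral at $\tau=4^{-i}$, we get $\sum_i2^{(-1+\eta)i}\lesssim L^{-1+\eta}$.

For $(a,b)=(P_\tau u,P_\tau h)$, the other two terms of \eqref{three} contribute at most
\[
C\sum_i\int_0^\infty\big(\tau^{-(1+\eta)/2}+2^i\tau^{-\eta/2}\big)e^{-c\tau4^i}d\tau\lesssim L^{-1+\eta}.
\]
For $(a,b)=(P_\tau h,P_\tau u)$, the third term contributes at most
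\[
C\sum_i2^{\eta i}\int_0^\infty\tau^{-1/2}e^{-c\tau4^i}d\tau\lesssim L^{-1+\eta}.
\]
The second term contributes at most
\[
CL^{-1+\eta}\int_0^\infty\|\nabla P_\tau h^\epsilon\|_\infty\,d\tau\lesssim L^{-1+\eta}\sum_{j:\,2^j\lesssim1/\epsilon}\int_0^\infty4^je^{-c\tau4^j}d\tau\lesssim RL^{-1+\eta}.\qedhere
\]
\end{proof}

On $\Omega_R$, Lemma \ref{lem:grad} yields $\sigma^2\int_0^{T_0}|D\chi_2|^2dt\lesssim R^{2+2\eta}L^{-2+2\eta}\le R^{3/5}$. Suppose for a moment that the initial points are independent and uniform on $\T^2$, and independent of $(u,w)$. Condition on $w$ and apply Lemma \ref{lem:ito} with $a=R^{7/8}$. Then let $n\to\infty$. This is allowed because only finitely many $B_k$ enter $Q$, their approximations converge in $L^1(\mu)$, and $u$ is stationary. We find that the event
\[
\mathcal B\triangleq\Omega_R\cap\Big\{\sup_{t\le T_0}\Big|\int_0^t(Q(u,u)-m(r_s))\,ds\Big|>2R^{7/8}\Big\}
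\]
has probability at most $4\exp(-cR^{23/20})$.

We return to the actual initial points. The event $\mathcal B$ is determined by $(u,w,\tilde x,\tilde y)$. Conditionally on $(u,w,x,y)$, the pair $(\tilde x,\tilde y)$ has a density bounded by $C\epsilon^{-4}$. Therefore, however $x$ and $y$ depend on $u$,
\begin{equation}\label{second}
\PP(\mathcal B)\lesssim e^{48R}\exp(-cR^{23/20})\lesssim1/R.
\end{equation}
Inserting \eqref{mean}, \eqref{second} and the bounds on the first chaos into \eqref{decomp}, we obtain \eqref{goal}. This proves Proposition \ref{prop:step}.

\section{Conclusion of the proof of Theorem \ref{thm}}

\subsection{Separation: proof of part (3)}

Part (3) is the case $\kappa=0$, $\Lambda=\rho_0$ of the following statement.

\begin{corollary}\label{cor}
Let $R$ be sufficiently large, $\Lambda\ge R$ and $\kappa\le e^{-\Lambda}$. For $\cF_0$-measurable $x,y$, outside an event of probability $C/R$, the condition $\Lambda/4\le\rho_0\le\Lambda$ implies
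\[
\Big|\frac{\rho_t}{\rho_0e^{-\lambda t}}-1\Big|\le CR^{-1/8}\qquad\text{whenever }\Lambda e^{-\lambda t}\ge R.
\]
\end{corollary}

\begin{proof}
Let $R_i=\Lambda q^i/6$. For every $i\ge0$ with $R_i\ge R/6$, apply Proposition \ref{prop:step} at time $iT_0$ with parameter $R_i$. The exceptional events have total probability at most $C\sum_iR_i^{-1}\lesssim1/R$. We work outside them, and put $X_t=\rho_te^{\lambda t}/\rho_0$.

If $|X_{iT_0}-1|\le\frac13$, then $\rho_{iT_0}\in[R_i,8R_i]$. Hence, for $t\in[iT_0,(i+1)T_0]$,
\[
|X_t-X_{iT_0}|\lesssim R_i^{7/8}q^{-i}/\rho_0\lesssim R_i^{-1/8}.
\]
Since $\sum_iR_i^{-1/8}\lesssim R^{-1/8}$, the condition $|X_{iT_0}-1|\le\frac13$ propagates by induction when $R$ is large, and the claim follows.
\end{proof}

\subsection{Dissipation: proof of part (4)}

Let $w=\sqrt{2\kappa}\,W$, and let $\E^W$ denote the expectation over $W$ only. The solution with velocity $u^\epsilon$ is $\E^W\theta_0(\phi^{\epsilon,w}_{t,0}(x))$. The flows preserve area and converge uniformly in probability. Approximating $\theta_0$ by continuous functions, we see that these solutions converge in $L^2(\Omega\times\T^2)$ to
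\[
\theta^\kappa(t,x)=\E^W\theta_0(\phi^w_{t,0}(x)).
\]
The energy is non-increasing for each $\epsilon$, so $\cE_\kappa$ is non-decreasing. It is therefore enough to prove
\begin{equation}\label{two}
\lim_{s\to\infty}\limsup_{\kappa\to0}\cE_\kappa(t_\kappa-s)=0,\qquad\liminf_{\kappa\to0}\cE_\kappa(t_\kappa-s)>0\quad\text{for all large }s.
\end{equation}

By Lemma \ref{lem:facts}, $-u(t-\cdot)$ has the law of $u$ on $[0,t]$, and the reversed increments of $w$ are again Brownian. Thus $\phi^w_{t,0}$ and $\phi^w_{0,t}$ are interchangeable in the computation of $\cE_\kappa(t)$. Since the flow preserves area,
\begin{equation}\label{variance}
\cE_\kappa(t)=\E\int\operatorname{Var}^W\big(\theta_0(\phi^w_{0,t}(x))\big)\,dx=\frac12\,\E\int|\theta_0(\phi^w_{0,t}(x))-\theta_0(\phi^{w'}_{0,t}(x))|^2dx,
\end{equation}
where $w'$ is an independent copy of $w$. We include $w'$ in the filtration. The law of $u$ is invariant under translations. With Fourier coefficients normalized by $\|\theta_0\|_{L^2}^2=\sum_k|\hat\theta_k|^2$, we get
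\begin{equation}\label{fourier}
\cE_\kappa(t)=\sum_k|\hat\theta_k|^2\,\E[1-\cos(k\cdot r_t)],\qquad r_t\triangleq\phi^w_{0,t}(0)-\phi^{w'}_{0,t}(0).
\end{equation}

Put $\Lambda=\log(1/\kappa)$. By Doob's inequality, $\PP(\sup_{[0,T_0]}|w|>\kappa^{1/3})\lesssim\kappa^{1/3}$. Applying \eqref{compare} with $\delta=\kappa^{1/3}$ and then Markov's inequality, we obtain for every $i$
\begin{equation}\label{shadow}
\PP\Big(\sup_x|\phi^w_{iT_0,(i+1)T_0}(x)-\phi_{iT_0,(i+1)T_0}(x)|>\tfrac12\kappa^{1/4}\Big)\lesssim\kappa^{1/20}.
\end{equation}
The same holds for $w'$.

\subsubsection{Before the critical time}

Define $R_0=\Lambda/10$ and $R_{i+1}=qR_i-C_1R_i^{7/8}$, with $C_1$ to be fixed. Suppose that $R_i$ is large and $|r_{iT_0}|\le e^{-R_i}$. Let $x,y$ be the positions of the two particles at time $iT_0$, and let $z=x+(2e^{-R_i},0)$. Both $|x-z|$ and $|y-z|$ lie in $[e^{-R_i},3e^{-R_i}]$.

Apply Proposition \ref{prop:step}, with zero diffusivity and parameter $R_i/2$, to the pairs $(x,z)$ and $(y,z)$. Together with \eqref{shadow} and $\kappa^{1/4}\le e^{-R_i}$, this gives
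\[
\PP\big(|r_{iT_0}|\le e^{-R_i},\ |r_{(i+1)T_0}|>e^{-R_{i+1}}\big)\lesssim R_i^{-1}+\kappa^{1/20},
\]
provided that $C_1$ is a sufficiently large constant.

We have $R_{i+1}=qR_i(1-q^{-1}C_1R_i^{-1/8})$. By induction and a geometric sum, $\frac12R_0q^i\le R_i\le R_0q^i$ as long as $R_0q^i\ge R$, where $R$ is large. For such $i$ we conclude, starting from $r_0=0$, that
\[
\PP(|r_{iT_0}|>e^{-R/2})\lesssim R^{-1}+\kappa^{1/20}\log\Lambda.
\]
Take $i=\lceil(t_\kappa-s)/T_0\rceil$ and $R=qe^{\lambda s}/10$, so that $R_0q^i\ge R$. By \eqref{fourier} and monotonicity,
\[
\limsup_{\kappa\to0}\cE_\kappa(t_\kappa-s)\le\sum_k|\hat\theta_k|^2\min\{2,\ |k|^2e^{-R}+C/R\}.
\]
The right side tends to zero as $s\to\infty$. This is the first half of \eqref{two}.

\subsubsection{At the critical time}

Let $w''$ agree with $w'$ on $[0,T_0]$ and have the same increments as $w$ afterwards. A variance dominates the mean of a conditional variance. Conditioning in \eqref{variance} on the increments of $w$ after $T_0$, we obtain
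\begin{equation}\label{lower}
\cE_\kappa(t)\ge\sum_k|\hat\theta_k|^2\,\E[1-\cos(k\cdot r''_t)],\qquad r''_t\triangleq\phi^w_{0,t}(0)-\phi^{w''}_{0,t}(0).
\end{equation}
By \eqref{shadow}, $|r''_{T_0}|\le\kappa^{1/4}$ with probability tending to one. Given $u$, the two positions at time $T_0$ are independent. By Lemma \ref{lem:nash}, their approximations have densities bounded by $C/\kappa$, uniformly in $\epsilon$. Hence $\PP(|r''_{T_0}|<\kappa)\lesssim\kappa$. Thus $-\log|r''_{T_0}|\in[\Lambda/4,\Lambda]$ with probability tending to one.

After time $T_0$ the particles share the same Brownian increments, so Corollary \ref{cor} applies. Let $R$ be large, and let $t=t_\kappa+T_0-\lambda^{-1}\log R$, so that $\Lambda e^{-\lambda(t-T_0)}=R$. For small $\kappa$,
\[
\PP\big(e^{-2R}\le|r''_t|\le e^{-R/8}\big)\ge\tfrac12.
\]
Fix $k\ne0$ with $\hat\theta_k\ne0$, and take $R$ so large that $|k|e^{-R/8}\le1$. On the event above,
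\[
(1-\cos(k\cdot r''_t))+(1-\cos(k^\perp\cdot r''_t))\ge\tfrac14|k|^2|r''_t|^2\ge\tfrac14e^{-4R}.
\]
The law of $r''_t$ is invariant under rotation by $\pi/2$, so the two terms on the left have the same expectation. By \eqref{lower},
\[
\liminf_{\kappa\to0}\cE_\kappa(t_\kappa+T_0-\lambda^{-1}\log R)\ge\tfrac1{16}|\hat\theta_k|^2e^{-4R}>0
\]
for every sufficiently large $R$. This is the second half of \eqref{two}, and the proof of Theorem \ref{thm} is complete. \qed

\section{Appendix}

\subsection{The stationary solution}

Let $\mathcal P$ be the Leray projection, $B(a,b)=-\mathcal P\operatorname{div}(a\otimes b)$, $B(u)=B(u,u)$ and $B_k=\langle B,e_k\rangle$. Let $\Pi_n$ project onto the modes $|k|\le n$, and let $\mu_n$ be the corresponding marginal of $\mu$. On the range of $\Pi_n$, the vector field $\Pi_nB$ has zero divergence and conserves $\|\nabla u\|_{L^2}^2$. Hence it preserves $\mu_n$, and the Galerkin system with generator $S+\Pi_nB\cdot D$ has a stationary solution $u^{(n)}$ with marginal $\mu_n$.

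\begin{lemma}\label{lem:facts}
The stationary solution $u$ of \eqref{nse} has the following properties.
\begin{enumerate}
\item Any finite family of modes of $u^{(n)}$ converges in law in $C([0,T])$ to the corresponding modes of $u$.
\item There are independent standard Brownian motions $\beta_k$ such that
\begin{equation}\label{modes}
du_k=(-\nu|k|^2u_k+B_k(u))\,dt+\sigma\,d\beta_k.
\end{equation}
Here $B_k(u)=\lim_{n\to\infty}B_k(u^{1/n})$ in every $L^p(\mu)$, $p<\infty$. All these variables are centered, and $\|B_k\|_{L^p(\mu)}\lesssim_p|k|$.
\item The law of $u$ is invariant under spatial translations, under rotation by $\pi/2$, and, on $[0,T]$, under $u\mapsto-u(T-\cdot)$.
\end{enumerate}
\end{lemma}

Part (1) and equation \eqref{modes} are the Galerkin construction of \cite{DD02}, combined with the uniqueness results of \cite{DD02,AF04}. Convergence along a subsequence would suffice for all our arguments. The variable $B_k(u^{1/n})$ is centered because the mean of $u^{1/n}\otimes u^{1/n}$ is constant in space. Wick's formula bounds its variance by $C|k|^2\sum_{l\ne0,k}|l|^{-2}|k-l|^{-2}\lesssim|k|^2$. Dominated convergence and hypercontractivity give the remaining claims in part (2). The symmetries in part (3) hold for $u^{(n)}$ and pass to the limit. For the last one, note that time reversal and $u\mapsto-u$ each change the sign of $\Pi_nB\cdot D$ and leave $S$ unchanged.

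\subsection{Preliminaries}

A continuous local martingale $M$ with $M_0=0$ satisfies
\begin{equation}\label{expmart}
\PP\Big(\sup_{t\le T}|M_t|\ge a,\ \langle M\rangle_T\le b\Big)\le2e^{-a^2/(2b)}.
\end{equation}
For continuous $F:\T^2\to\R^4$ and $4/p<\alpha'<1$, Morrey's inequality \cite[Theorem 8.2]{DPV12} gives
\begin{equation}\label{morrey}
\sup_{x\ne y}\frac{|F(x)-F(y)|}{|x-y|^{\alpha'-4/p}}\lesssim_{\alpha',p}\Big(\iint\frac{|F(x)-F(y)|^p}{|x-y|^{\alpha'p}}\,dx\,dy\Big)^{1/p}.
\end{equation}

\begin{lemma}[{\cite[Chapter 2]{BCD11}}]\label{lem:heat}
For mean-zero $a$ on $\T^2$ and $\tau\ge0$,
\[
\|\Delta_ia\|_\infty\lesssim2^i\|a\|_{L^2},\qquad\|\Delta_ia\|_\infty\lesssim2^{-i}\|\nabla a\|_\infty,\qquad\|\Delta_ie^{\nu\tau\Delta}a\|_\infty\lesssim e^{-c\tau4^i}\|\Delta_ia\|_\infty.
\]
A multiplier that is smooth away from the origin and homogeneous of degree $j$ acts on the $i$-th block with $L^\infty$ operator norm $\lesssim2^{ji}$. For a fixed cut-off $f$, the multipliers $f(\epsilon k)$ are bounded on $L^\infty$ uniformly in $\epsilon$.
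\end{lemma}

\begin{lemma}[Sewing lemma, \cite{G04}]\label{lem:sew}
Let $\Xi$ be continuous and satisfy $|\Xi_{s,t}-\Xi_{s,\tau}-\Xi_{\tau,t}|\le K(t-s)^\zeta$ for $s\le\tau\le t$, where $\zeta>1$. Then its Riemann sums over $[s,t]$ converge to a limit $I_{s,t}$, and $|I_{s,t}-\Xi_{s,t}|\lesssim_\zeta K(t-s)^\zeta$.
\end{lemma}

\begin{lemma}[Nash's estimate, \cite{N58}]\label{lem:nash}
Let $v$ be a divergence-free field on $\T^2$ that is continuous in time and smooth in space. The fundamental solution of $\partial_t+v\cdot\nabla-\kappa\Delta$ from time $0$ to time $t$ is bounded by $C(1+(\kappa t)^{-1})$, where $C$ does not depend on $v$.
\end{lemma}

The constant is independent of $v$ because Nash's argument uses only the $L^1$ contraction and the $L^2$ energy identity, for the equation and its adjoint.

\end{document}
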